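\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathscr D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\TT}{\mathfrak T}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title[A short proof of the separated bump theorems]{A short proof of the separated bump theorems on spaces of homogeneous type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the weak and strong type inequalities of Anderson, Cruz-Uribe and Moen for Calder\'on-Zygmund operators with separated logarithmic bumps. The bump condition is used once, through Chebyshev's inequality, and the testing inequality comes from summing a geometric series. No Orlicz maximal operator or weighted endpoint estimate is needed. With one further step the method proves the separated bump conjecture for all $1<p<\infty$ and all Young functions whose complementary functions satisfy the appropriate $B_p$ conditions.
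\end{abstract}

\maketitle

\section{Introduction and main results}

Let $T$ be a Calder\'on-Zygmund operator and let $1<p<\infty$. The two-weight $A_p$ condition on a pair $(u,\s)$ does not imply that
\begin{equation}\label{eq:main}
\|T(f\s)\|_{L^p(u)}\le C\|f\|_{L^p(\s)}.
\end{equation}
Following P\'erez \cite{P}, one strengthens it by replacing averages with Orlicz norms, or ``bumps.'' Lerner \cite{Le1} and, for $p=2$, Nazarov, Reznikov, Treil and Volberg \cite{NRTV} showed that bumping both weights simultaneously is sufficient. Cruz-Uribe, Reznikov and Volberg \cite{CRV} conjectured that the weights can be bumped one at a time, and proved this for logarithmic bumps in $\mathbb R^n$; see also Hyt\"onen and P\'erez \cite{HP}. Anderson, Cruz-Uribe and Moen \cite{ACM} extended the logarithmic theorem to spaces of homogeneous type. Our purpose is to give a simpler proof of their result.

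We first fix the setting. A space of homogeneous type $(X,\rho,\mu)$ consists of a set, a quasimetric with triangle constant $\kappa$, and a doubling Borel measure for which every ball $B_\rho(x,r)$ has positive finite measure. A Calder\'on-Zygmund operator is a bounded linear operator on $L^2(\mu)$ such that, for bounded $f$ with bounded support,
\[
Tf(x)=\int_XK(x,y)f(y)\,d\mu(y)\quad\text{for a.e. }x\notin\operatorname{supp}f.
\]
Here $|K(x,y)|\le C/\mu(B_\rho(x,\rho(x,y)))$ and, for some $\omega>0$,
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|
\le \Big(\frac{\rho(x,x')}{\rho(x',y)}\Big)^{\omega}\frac{C}{\mu(B_\rho(x',\rho(x',y)))}
\]
whenever $\rho(x,x')\le\omega\rho(x',y)$.

A Young function is a continuous, convex, increasing function $A$ on $[0,\infty)$ with $A(0)=0$ and $A(t)/t\to\infty$ as $t\to\infty$. Its complementary function is $\bar A(t)=\sup_{s>0}(st-A(s))$. We write $A\in B_p$ if $[A]_{B_p}=\int_1^\infty A(t)t^{-p-1}\,dt<\infty$. Put
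\[
\av hE=\frac1{\mu(E)}\int_Eh\,d\mu,\qquad
\|h\|_{A,E}=\inf\{\lambda>0:\av{A(|h|/\lambda)}E\le1\}.
\]
A weight is a non-negative measurable function that is finite a.e.\ and is not zero a.e. We identify a weight $u$ with the measure $u\,d\mu$. The separated bump constants are the following suprema over balls:
\[
[u,\s]_{A,p}=\sup_{B_\rho}\|u^{1/p}\|_{A,B_\rho}\av\s{B_\rho}^{1/p'},\qquad
[\s,u]_{B,p'}=\sup_{B_\rho}\av u{B_\rho}^{1/p}\|\s^{1/p'}\|_{B,B_\rho}.
\]
As usual, norm inequalities are proved for bounded $f$ with bounded support and extended by density.

The next two statements are Theorems 1.5 and 1.6 of \cite{ACM}. In both, $\delta>0$ and
\begin{equation}\label{eq:log}
A(t)=t^p\log(e+t)^{p-1+\delta},\qquad B(t)=t^{p'}\log(e+t)^{p'-1+\delta}.
\end{equation}

\begin{theorem}\label{thm:weak}
If $[u,\s]_{A,p}<\infty$, then
\[
\|T(f\s)\|_{L^{p,\infty}(u)}\le C(T,X,p,\delta)[u,\s]_{A,p}\|f\|_{L^p(\s)}.
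\]
\end{theorem}

\begin{theorem}\label{thm:strong}
If $[u,\s]_{A,p}$ and $[\s,u]_{B,p'}$ are finite, then
\[
\|T(f\s)\|_{L^p(u)}\le C(T,X,p,\delta)\big([u,\s]_{A,p}+[\s,u]_{B,p'}\big)\|f\|_{L^p(\s)}.
\]
\end{theorem}

After the reduction to sparse operators, the proof in \cite{ACM} goes through the double bump theorem, a weighted weak $(1,1)$ inequality, an extrapolation argument and the testing theorem of Lacey, Sawyer and Uriarte-Tuero \cite{LSU}. The shortest later proof that we know comes from the work of Lacey \cite{La1} and Li \cite{Li}, as presented by Lerner \cite[Sections 2, 3 and 5]{Le2}. It also reduces matters to a testing inequality for sparse operators. To verify that inequality it uses a mixed estimate of Hyt\"onen \cite{H}, which can be derived from the Cascante--Ortega--Verbitsky inequality and a Kolmogorov-type estimate. It also uses P\'erez's theorem on Orlicz maximal operators \cite{P}, a decomposition by the size of a quotient of local norms, and a self-improvement property of logarithmic bumps.

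We replace all of these tools by one observation. Call two cubes equivalent if their averages of $\s$ have the same dyadic size, and let the \emph{depth} of a cube be the number of its equivalent ancestors in the sparse family. At a fixed depth, the sparse sum is pointwise comparable to its largest term. Its contribution to the testing inequality has two immediate bounds: one is independent of the depth, and the other decays geometrically. Their geometric mean is summable. Sorting cubes by the size of an average is a familiar device, and the closest precedents we know are Rahm and Spencer \cite{RS} and Domingo-Salazar, Lacey and Rey \cite{DLR}; the latter also count generations within each class.

The two preliminary reductions are known, but we prove them so that no part of the work is left to a citation. Apart from standard measure theory, we quote only the existence of dyadic cubes and the unweighted weak $(1,1)$ bound for $T$.

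The method also gives the general statement conjectured in \cite{CRV} and \cite[Section 1]{ACM}. The normalization in it can always be arranged by dilating the arguments of $A$ and $B$.

\begin{theorem}\label{thm:general}
Let $A$ and $B$ be Young functions with $A(1)=B(1)=1$, $\bar A\in B_{p'}$ and $\bar B\in B_p$. Then, with $C=C(T,X,p)$,
\begin{align*}
\|T(f\s)\|_{L^{p,\infty}(u)}&\le C[\bar A]_{B_{p'}}^{1/p'}[u,\s]_{A,p}\|f\|_{L^p(\s)},\\
\|T(f\s)\|_{L^p(u)}&\le C\big([\bar A]_{B_{p'}}^{1/p'}[u,\s]_{A,p}+[\bar B]_{B_p}^{1/p}[\s,u]_{B,p'}\big)\|f\|_{L^p(\s)}.
\end{align*}
\end{theorem}

Versions of this with an additional penalty are due to Lacey \cite{La1} and Li \cite{Li}. Zhou \cite{Z} recently proved the case $p=2$ for positive operators on filtered spaces, and hence for singular integrals on $\mathbb R^n$, when $A(\sqrt t)$ and $B(\sqrt t)$ are Young functions. The final section of \cite{Z} discusses extensions to other exponents. We impose no such convexity assumption.

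Section \ref{sec:cubes} collects the facts about cubes, and Section \ref{sec:reduction} contains the two reductions. The new argument is in Section \ref{sec:testing}, and Theorems \ref{thm:weak} and \ref{thm:strong} are deduced in Section \ref{sec:proof}. Section \ref{sec:general}, which is not needed for them, proves Theorem \ref{thm:general}. Implicit constants never depend on the functions, the weights or the particular sparse family.

\section{Dyadic cubes and sparse families}\label{sec:cubes}

We use the following construction of Hyt\"onen and Kairema \cite[Theorems 2.2 and 4.1]{HK}.

\begin{theorem}\label{thm:cubes}
There are constants $0<\tau\le1/(2\kappa)$ and $c_0,C_0>0$, and finitely many grids $\D^j=\bigcup_{k\in\mathbb Z}\D^j_k$, such that:
\begin{enumerate}
\item each $\D_k^j$ is a countable Borel partition of $X$, refined by $\D^j_{k+1}$;
\item each $Q\in\D_k^j$ satisfies $B_\rho(x_Q,c_0\tau^k)\subset Q\subset B_\rho(x_Q,C_0\tau^k)$ for some $x_Q$;
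\item each ball of radius $r$ lies in a cube of one of the grids whose diameter is at most $C_0r$.
\end{enumerate}
\end{theorem}

By doubling, the cubes and balls in (2) and (3) have comparable measures, and the parent of a cube $Q$ has measure at most $C_1\mu(Q)$. Every open set is a countable union of cubes of any one grid. Hence, by the martingale convergence theorem, the dyadic averages of $\chi_E$ converge a.e.\ to $\chi_E$ for each measurable set $E$.

For a locally integrable weight $w$, the dyadic maximal operator $M_w$, formed with $w$-averages in one grid, is weak $(1,1)$ with constant $1$. It is therefore bounded on $L^p(w)$ with norm at most $p'$. Let $M$ be the maximum of the unweighted dyadic maximal operators of all the grids. It is weak $(1,1)$, and by (3) we have $\av{|h|}{B_\rho}\lesssim Mh(x)$ for $x\in B_\rho$.

The operator $T$ extends to a bounded map from $L^1(\mu)$ to $L^{1,\infty}(\mu)$; see \cite[Chapter III]{CW}. By truncation, its kernel representation remains valid for integrable functions with bounded support.

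A family $S$ of cubes from one grid, regarded as sets, is $\eta$-sparse, $0<\eta<1$, if there are disjoint sets $E(Q)\subset Q$ with $\mu(E(Q))\ge\eta\mu(Q)$. We write $\gamma=1-\eta$.

\begin{lemma}\label{lem:decay}
Let $S$ be a finite $\eta$-sparse family with a largest cube $P$. Let $m_n$ be the total measure of the cubes having exactly $n$ strict ancestors in $S$. Then $m_n\le\eta^{-1}\gamma^n\mu(P)$.
\end{lemma}

\begin{proof}
Put $t_n=\sum_{k\ge n}m_k$. Sparseness gives $\eta t_n\le m_n$, so $t_{n+1}=t_n-m_n\le\gamma t_n$. Also $m_n\le t_n$ and $t_0\le\eta^{-1}\mu(P)$.
\end{proof}

\section{Reduction to testing conditions}\label{sec:reduction}

The first reduction originates with Lerner \cite{Le1}. We follow the proof of Lerner and Ombrosi \cite{LO}, which builds on Lacey \cite{La2} and was adapted to spaces of homogeneous type by Lorist \cite{Lo}.

\begin{proposition}\label{prop:sparse}
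Let $f$ and $g$ be integrable with bounded support. There are $\eta$-sparse families $S_j\subset\D^j$, with $\eta=\eta(T,X)$, such that
\[
\int_X|Tf||g|\,d\mu\le C(T,X)\sum_j\sum_{Q\in S_j}\av{|f|}Q\av{|g|}Q\,\mu(Q).
\]
\end{proposition}

\begin{proof}
Choose a cube $Q_0$ containing both supports, and work in its grid. For a cube $Q$ of generation $k$ put $Q^*=B_\rho(x_Q,N\tau^k)$, where $N\ge2\kappa C_0$. Then $P^*\subset Q^*$ for every descendant $P$ of $Q$. If $N$ is large enough, the smoothness condition applies to $x,x'\in Q$ and $y\notin Q^*$. Summing over annuli centered at $x'$ gives
\begin{equation}\label{eq:tail}
\int_{X\setminus Q^*}|K(x,y)-K(x',y)||h(y)|\,d\mu(y)\lesssim Mh(x'),\qquad x,x'\in Q.
\end{equation}

Fix $Q$ and put $h=f\chi_{Q^*}$. By the weak $(1,1)$ bounds, if $\lambda$ is a large fixed multiple of $\av{|f|}{Q^*}$, then
\[
\Omega=\{x\in Q:\max(|Th(x)|,Mh(x))>\lambda\}
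\]
has measure at most $\mu(Q)/(4C_1)$. Let $P$ run over the maximal descendants of $Q$ with $\mu(P\cap\Omega)>\mu(P)/(2C_1)$. These cubes cover $\Omega$ up to a null set, and $\sum\mu(P)\le\mu(Q)/2$. Comparing $P$ with its parent gives $\mu(P\cap\Omega)\le\mu(P)/2$.

Since $Mh\le\lambda$ on $P\setminus\Omega$, we have $\av{|f|}{P^*}\lesssim\lambda$. Thus $|T(f\chi_{P^*})|\lesssim\lambda$ outside a set of measure $\mu(P)/4$. It follows that
\[
|T(h\chi_{X\setminus P^*})|\le|Th|+|T(f\chi_{P^*})|\lesssim\lambda
\]
on a subset of $P\setminus\Omega$ of positive measure. Applying \eqref{eq:tail} to $P$, with $x'$ in this subset, gives $|T(h\chi_{X\setminus P^*})|\lesssim\lambda$ a.e.\ on $P$. Therefore, almost everywhere,
\[
|T(f\chi_{Q^*})|\chi_Q\le C\av{|f|}{Q^*}\chi_Q+\sum_P|T(f\chi_{P^*})|\chi_P.
\]

Iterate this from $Q_0$. The $n$th remainder is supported on a set of measure at most $2^{-n}\mu(Q_0)$. We obtain a $\frac12$-sparse family $S$ with $|Tf|\lesssim\sum_{Q\in S}\av{|f|}{Q^*}\chi_Q$ a.e.\ on $Q_0$.

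Finally, Theorem \ref{thm:cubes}(3) gives cubes $\widehat Q\supset Q^*$ with $\mu(\widehat Q)\lesssim\mu(Q)$, so
\[
\int_X|Tf||g|\,d\mu\lesssim\sum_{Q\in S}\av{|f|}{\widehat Q}\av{|g|}{\widehat Q}\,\mu(E(Q)).
\]
For each distinct set $R$ among the $\widehat Q$, let $E'(R)=\bigcup_{\widehat Q=R}E(Q)$. These are disjoint sets with $E'(R)\subset R$ and $\mu(E'(R))\gtrsim\mu(R)$. Sorting the cubes $R$ by grid finishes the proof.
\end{proof}

Now let $S$ be a finite family in one grid, and let $u,\s$ be integrable on balls. Define
\[
T^S_Rh=\sum_{Q\in S,\,Q\subset R}\av hQ\chi_Q,\qquad
\Lambda(f,g)=\sum_{Q\in S}\av{f\s}Q\av{gu}Q\,\mu(Q).
\]
Let $\TT$ and $\TT'$ be the least constants such that, for all $R\in S$,
\[
\|T_R^S\s\|_{L^p(u)}\le\TT\,\s(R)^{1/p},\qquad
\|T_R^Su\|_{L^{p'}(\s)}\le\TT'u(R)^{1/p'}.
\]
The second reduction is due to Lacey, Sawyer and Uriarte-Tuero \cite{LSU}. We use a form of the parallel stopping argument in \cite{H} that gives both inequalities together.

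\begin{proposition}\label{prop:testing}
For bounded $f,g\ge0$ and measurable sets $E$,
\[
\Lambda(f,g)\lesssim_p(\TT+\TT')\|f\|_{L^p(\s)}\|g\|_{L^{p'}(u)},\qquad
\Lambda(f,\chi_E)\lesssim_p\TT'\|f\|_{L^p(\s)}u(E)^{1/p'}.
\]
\end{proposition}

\begin{proof}
Discard the cubes whose terms in $\Lambda$ vanish. Let $\alpha_Q$ be the least integer power of $2$ that bounds $\s(P)^{-1}\int_Pf\,d\s$ for all $P\in S$ containing $Q$. Let $F(Q)$ be the largest cube of $S$ that contains $Q$ and has the same value of $\alpha$, and let $\cF$ be the set of all $F(Q)$. Define $\beta_Q$, $G(Q)$ and $\cG$ in the same way from $g$ and $u$.

Cubes of $\cF$ with equal $\alpha$ are disjoint, and $\alpha_Q<2M_\s f$ on $Q$. Summing a geometric series at each point, and arguing likewise for $\cG$, we get
\begin{equation}\label{eq:principal}
\sum_{F\in\cF}\alpha_F^p\s(F)\lesssim\|f\|_{L^p(\s)}^p,\qquad
\sum_{G\in\cG}\beta_G^{p'}u(G)\lesssim\|g\|_{L^{p'}(u)}^{p'}.
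\end{equation}
Let $\pi Q$ be the smaller of $F(Q)$ and $G(Q)$. Since $\alpha$ and $\beta$ are monotone along chains, they take the same values at $\pi Q$ as at $Q$. With $c_P=\sum_{\pi Q=P}\av\s Q\av uQ\mu(Q)$, we thus have
\[
\Lambda(f,g)\le\sum_{P\in\cF}\alpha_P\beta_Pc_P+\sum_{P\in\cG}\alpha_P\beta_Pc_P=I_1+I_2.
\]

Write $c_P=\int_Ph_P\,du$, where $h_P=\sum_{\pi Q=P}\av\s Q\chi_Q$. For $F\in\cF$ we have $\sum_{F(P)=F}h_P^p\le(T^S_F\s)^p$. By H\"older's inequality and \eqref{eq:principal},
\begin{align*}
I_2&\le\Big(\sum_{F\in\cF}\alpha_F^p\int(T^S_F\s)^p\,du\Big)^{1/p}
\Big(\sum_{P\in\cG}\beta_P^{p'}u(P)\Big)^{1/p'}\\
&\lesssim\TT\|f\|_{L^p(\s)}\|g\|_{L^{p'}(u)}.
\end{align*}
By symmetry, $I_1\lesssim\TT'\|f\|_{L^p(\s)}\|g\|_{L^{p'}(u)}$. This proves the first inequality.

If $g=\chi_E$, we estimate $I_2$ instead by $c_P\le\int_PT_P^Su\,d\s\le\TT'\s(P)^{1/p}u(P)^{1/p'}$. Now $\beta_P=2^{-i}$ with $i\ge0$. For fixed $i$, the cubes $P\in\cG$ are disjoint and lie in $\{M_u\chi_E>2^{-i-1}\}$. H\"older's inequality gives
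\[
I_2\le\TT'\sum_{i\ge0}2^{-i}\|2M_\s f\|_{L^p(\s)}\big(2^{i+1}u(E)\big)^{1/p'}
\lesssim\TT'\|f\|_{L^p(\s)}u(E)^{1/p'}.\qedhere
\]
\end{proof}

\section{The testing inequality}\label{sec:testing}

Let $S$ be a finite $\eta$-sparse family, and suppose that
\begin{equation}\label{eq:bump}
\av uQ^{1/p}\|\s^{1/p'}\|_{B,Q}\le1,\qquad Q\in S,
\end{equation}
where $B$ is a Young function. Fix $R\in S$. Discard the cubes not contained in $R$ and those with $\s(Q)=0$. Put
\[
a_Q=\av uQ\av\s Q^{p-1},\qquad
\ell(Q)=\lfloor\log_2\av\s Q\rfloor,\qquad
\Sigma_z=\{2^z\le\s<2^{z+1}\}\quad(z\in\mathbb Z).
\]
We call $\ell(Q)$ the \emph{level} of $Q$. Note that $\av\s Q^pu(Q)=a_Q\s(Q)$. Finally, define
\[
\e_m=2^{(1-m)(p-1)}B^{-1}(2^{m+3})^p\quad(m\ge-2),\qquad \e_m=0\quad(m<-2).
\]
The following lemma is our only use of \eqref{eq:bump}.

\begin{lemma}\label{lem:cheb}
For $Q\in S$ let $Z(Q)=\{z:a_Q\le\e_{z-\ell(Q)}\}$. Then
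\[
\sum_{z\in Z(Q)}\s(Q\cap\Sigma_z)\ge\tfrac12\s(Q).
\]
\end{lemma}

\begin{proof}
Put $s=\s/\av\s Q$. By \eqref{eq:bump}, $\av{B(a_Q^{1/p}s^{1/p'})}Q\le1$. Hence the subset of $Q$ where $4s<B(a_Q^{1/p}s^{1/p'})$ has $\s$-measure at most $\s(Q)/4$. So does the subset where $4s<1$. At the remaining points,
\[
s\ge1/4,\qquad a_Q\le s^{1-p}B^{-1}(4s)^p.
\]
If such a point lies in $\Sigma_z$ and $m=z-\ell(Q)$, then $2^{m-1}<s<2^{m+1}$. Therefore $m\ge-2$ and $a_Q\le\e_m$.
\end{proof}

In particular, $a_Q\le\sup_m\e_m$. Moreover, let $\cF\subset S$ be a family in which cubes of equal level are disjoint. Then, for $\theta>0$,
\begin{equation}\label{eq:pack}
\sum_{Q\in\cF}a_Q^\theta\s(Q)
\le2\sum_z\sum_{Q\in\cF}\e_{z-\ell(Q)}^\theta\,\s(Q\cap\Sigma_z)
\le2\Big(\sum_m\e_m^\theta\Big)\s(R).
\end{equation}

Let $\cS\subset S$; for logarithmic bumps we will simply take $\cS=S$. The \emph{depth} of $Q\in\cS$ is the number of cubes of $\cS$ that strictly contain $Q$ and have the same level. Let $\cS_n$ be the set of cubes of depth $n$, and put
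\[
V_n=\sum_{Q\in\cS_n}\av\s Q^pu(Q)=\sum_{Q\in\cS_n}a_Q\s(Q).
\]
For $P\in\cS_k$, let $\cS_n(P)$ consist of the cubes of $\cS_{k+n}$ that lie in $P$ and have level $\ell(P)$. Apply Lemma \ref{lem:decay} to the cubes of $\cS$ in $P$ of that level. Since $\av\s Q\le2\av\s P$ for each of them,
\begin{equation}\label{eq:decay}
\sum_{Q\in\cS_n(P)}\s(Q)\le2\eta^{-1}\gamma^n\s(P).
\end{equation}

\begin{lemma}\label{lem:depth}
Suppose $\sup_m\e_m<\infty$. Then
\begin{gather}
\Big\|\sum_{Q\in\cS}\av\s Q\chi_Q\Big\|_{L^p(u)}\le4\sum_{n\ge0}V_n^{1/p},\label{eq:triangle}\\
V_{k+n}\lesssim\sum_{P\in\cS_k}\min(a_P,\gamma^n)\,\s(P),\qquad k,n\ge0,\label{eq:min}
\end{gather}
where the implicit constant depends only on $p$, $\eta$ and $\sup_m\e_m$.
\end{lemma}

\begin{proof}
Cubes of equal level and equal depth are disjoint. So the cubes of $\cS_n$ containing a given point have distinct levels, and
\[
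\sum_{Q\in\cS_n}\av\s Q\chi_Q\le4\max_{Q\in\cS_n}\av\s Q\chi_Q
\le4\Big(\sum_{Q\in\cS_n}\av\s Q^p\chi_Q\Big)^{1/p}.
\]
The triangle inequality in $n$ gives \eqref{eq:triangle}.

The families $\cS_n(P)$, $P\in\cS_k$, partition $\cS_{k+n}$. The cubes of $\cS_n(P)$ are disjoint, so
\[
\sum_{Q\in\cS_n(P)}\av\s Q^pu(Q)\le2^p\av\s P^pu(P)=2^pa_P\s(P).
\]
The same sum equals $\sum_{Q\in\cS_n(P)}a_Q\s(Q)$, which is at most $C\gamma^n\s(P)$ by \eqref{eq:decay}. This proves \eqref{eq:min}.
\end{proof}

\begin{proposition}\label{prop:log}
If \eqref{eq:bump} holds with $B$ as in \eqref{eq:log}, then $\TT\le C(p,\delta,\eta)$.
\end{proposition}

\begin{proof}
For $t\ge1$ we have $B^{-1}(t)\approx t^{1/p'}\log(e+t)^{-(p'-1+\delta)/p'}$. Hence $\e_m\approx(m+3)^{-1-\delta(p-1)}$ for $m\ge-2$, and $\sum_m\e_m^\theta<\infty$ for some $0<\theta<1$. Take $\cS=S$. By \eqref{eq:min} with $k=0$, followed by \eqref{eq:pack},
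\[
V_n\lesssim\gamma^{(1-\theta)n}\sum_{P\in\cS_0}a_P^\theta\s(P)\lesssim\gamma^{(1-\theta)n}\s(R).
\]
Now \eqref{eq:triangle} gives $\|T^S_R\s\|_{L^p(u)}\lesssim\s(R)^{1/p}$.
\end{proof}

\section{Proof of Theorems \ref{thm:weak} and \ref{thm:strong}}\label{sec:proof}

Both weights have positive mass on all large balls, and $A(t)\ge t^p$. Thus $[u,\s]_{A,p}<\infty$ implies that $u$ and $\s$ are integrable on balls.

Every cube $Q$ lies in a ball $B_\rho$ of comparable measure. By convexity, $\|h\|_{B,Q}\le C(X)\|h\|_{B,B_\rho}$, and similarly for ordinary averages. So if $[\s,u]_{B,p'}$ is finite, \eqref{eq:bump} holds after $u$ is divided by $C[\s,u]_{B,p'}^p$. Proposition \ref{prop:log} then gives the first of the estimates
\[
\TT\lesssim[\s,u]_{B,p'},\qquad \TT'\lesssim[u,\s]_{A,p}
\]
for every finite $\eta$-sparse family. The second follows by interchanging $(u,A,p)$ and $(\s,B,p')$.

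Let $f$ and $g$ be bounded with bounded support. Apply Proposition \ref{prop:sparse} to $f\s$ and $gu$. Then apply Proposition \ref{prop:testing} to finite subfamilies of each $S_j$ and use monotone convergence. We obtain
\[
\int_X|T(f\s)||g|\,du\lesssim\big([u,\s]_{A,p}+[\s,u]_{B,p'}\big)\|f\|_{L^p(\s)}\|g\|_{L^{p'}(u)}.
\]
Theorem \ref{thm:strong} follows by duality.

If $E$ is a bounded measurable subset of $\{|T(f\s)|>\lambda\}$, the second inequality of Proposition \ref{prop:testing} gives in the same way
\[
\lambda u(E)\le\int_E|T(f\s)|\,du\lesssim[u,\s]_{A,p}\|f\|_{L^p(\s)}u(E)^{1/p'}.
\]
Rearranging and exhausting the level set proves Theorem \ref{thm:weak}.\qed

\section{General separated bump conditions}\label{sec:general}

Let $B(1)=1$ and $\bar B\in B_p$. We first check that
\begin{equation}\label{eq:sum}
\sum_m\e_m\lesssim_p[\bar B]_{B_p}.
\end{equation}
For $t=2^{m+3}\ge2$ put $r_t=2t/B^{-1}(t)$. Then $\bar B(r_t)\ge r_tB^{-1}(t)-t=t$. Since $\bar B(1)\le1$, we have $r_t>1$. Also
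\[
\e_m=C(p)\,t\int_{r_t}^\infty r^{-p-1}\,dr.
\]
For fixed $r$, the dyadic numbers $t$ with $r_t\le r$ are all at most $\bar B(r)$, so their sum is at most $2\bar B(r)$. This proves \eqref{eq:sum}.

The bound on the individual terms $\e_m$ gives $s^{p'}\lesssim[\bar B]_{B_p}^{p'-1}B(s)$ for $s\ge1$. In particular $[\bar B]_{B_p}\gtrsim1$, and
\begin{equation}\label{eq:compare}
\av\s E^{1/p'}\lesssim[\bar B]_{B_p}^{1/p}\|\s^{1/p'}\|_{B,E}.
\end{equation}
The analogous inequality holds for $u$ and $A$, so the weights are again integrable on balls. By the argument of Section \ref{sec:proof}, Theorem \ref{thm:general} now follows from \eqref{eq:sum} and the next result.

\begin{proposition}\label{prop:general}
If \eqref{eq:bump} holds and $\sum_m\e_m<\infty$, then $\TT^p\le C(p,\eta)\sum_m\e_m$.
\end{proposition}

\begin{proof}
Dividing $u$ and all the $\e_m$ by the same number preserves the conclusion of Lemma \ref{lem:cheb}, which is all that we use. So assume $\sum_m\e_m=1$, and keep the notation of Section \ref{sec:testing}.

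Let $L(Q)$ be the highest level of a cube of $S$ containing $Q$. For an integer $d\ge0$ let
\[
\cS=\{Q\in S:L(Q)-\ell(Q)=d\}.
\]
These families partition $S$. Within each of them,
\begin{equation}\label{eq:monotone}
Q\subset P\quad\Longrightarrow\quad\ell(Q)\ge\ell(P).
\end{equation}
We claim that for all $k\ge0$,
\begin{equation}\label{eq:claim}
V_k\lesssim\min(2^{-dp},\gamma^{k/4})\,\s(R).
\end{equation}
Given this, the proposition follows from \eqref{eq:triangle} by summing in $k$ and $d$.

\emph{Decay in $d$.} Assign to $Q\in\cS_k$ the largest cube $F\in S$ of level $L(Q)$ that contains it. The cubes assigned to one $F$ have equal level and depth, so they are disjoint. They also satisfy $\av\s Q\le2^{1-d}\av\s F$. The cubes $F$ of any one level are disjoint, so by \eqref{eq:pack},
\[
V_k\le2^{(1-d)p}\sum_Fa_F\s(F)\lesssim2^{-dp}\s(R).
\]

\emph{Decay in $k$.} Put $n=\lfloor k/2\rfloor$. By \eqref{eq:min}, it suffices to show that
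\begin{equation}\label{eq:goal}
\sum_{P\in\cS_0}\sum_{Q\in\cS_n(P)}\min(a_Q,\gamma^n)\,\s(Q)\lesssim\gamma^{n/2}\s(R).
\end{equation}
Let $w_z(E)=\s(E\cap\Sigma_z)/\s(E)$, with $w_z(E)=0$ if $\s(E)=0$, and let
\[
D(s,t)=s^{3/2}-t^{3/2}-\tfrac32t^{1/2}(s-t),\qquad s,t\ge0.
\]
Then $D\ge0$ by convexity, and $D(s,t)\ge s^{3/2}/4$ when $s>4t$. For $P\in\cS_0$ and $Q\in\cS_n(P)$ we claim that
\begin{equation}\label{eq:two}
\min(a_Q,\gamma^n)\le16\sum_z\e_{z-\ell(P)}w_z(P)+32\gamma^{n/2}\sum_zD(w_z(Q),w_z(P)).
\end{equation}

We may assume $a_Q>0$. Then $Z(Q)$ has at most $1/a_Q$ elements, and $\sum_{z\in Z(Q)}w_z(Q)\ge1/2$. Let $Z'$ consist of those $z\in Z(Q)$ with $w_z(Q)\le4w_z(P)$, and let $Z''=Z(Q)\setminus Z'$. If $\sum_{z\in Z'}w_z(Q)\ge1/4$, then
\[
a_Q\le4\sum_{z\in Z'}\e_{z-\ell(P)}w_z(Q)\le16\sum_z\e_{z-\ell(P)}w_z(P).
\]
Otherwise $\sum_{z\in Z''}w_z(Q)\ge1/4$, and H\"older's inequality gives
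\[
a_Q^{1/2}\le8\sum_{z\in Z''}w_z(Q)^{3/2}\le32\sum_zD(w_z(Q),w_z(P)).
\]
Since $\min(a_Q,\gamma^n)\le\gamma^{n/2}a_Q^{1/2}$, we get \eqref{eq:two} in both cases.

By \eqref{eq:decay}, the first term of \eqref{eq:two} contributes to \eqref{eq:goal} at most
\[
C\gamma^n\sum_z\sum_{P\in\cS_0}\e_{z-\ell(P)}\s(P\cap\Sigma_z)\le C\gamma^n\s(R).
\]

The second term telescopes. (A convexity defect of a different quantity is summed in this way in \cite{Z}.) Fix $z$ and put
\[
H(E)=\s(E)\big(w_z(E)-w_z(E)^{3/2}\big),
\]
so that $0\le H(E)\le\s(E\cap\Sigma_z)$. For a finite partition $E=\bigcup_iE_i$ the linear terms cancel, and
\begin{equation}\label{eq:H}
H(E)-\sum_iH(E_i)=\sum_iD(w_z(E_i),w_z(E))\,\s(E_i)\ge0.
\end{equation}

Partition $P\in\cS_0$ into the cubes of $\cS_n(P)$ and the remaining set. Let $P'$ run over the maximal cubes of $\cS_0$ strictly inside $P$. By \eqref{eq:monotone} and the definition of $\cS_0$, each $P'$ has higher level than $P$. By \eqref{eq:monotone} again, it contains no cube of $\cS_n(P)$, and so it lies in a single piece of the partition. Applying \eqref{eq:H} first to $P$ and then within each piece, we get
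\[
\sum_{Q\in\cS_n(P)}D(w_z(Q),w_z(P))\,\s(Q)\le H(P)-\sum_{P'}H(P').
\]
When we sum over $P\in\cS_0$, only the terms $H(P)$ of the maximal cubes remain on the right, and their sum is at most $\s(R\cap\Sigma_z)$. Summing in $z$ proves \eqref{eq:goal}, and hence \eqref{eq:claim}.
\end{proof}

\begin{remark}
Theorem \ref{thm:general} also gives the double bump theorem \cite[Theorem 1.4]{ACM}, with a constant allowed to depend on $p$. Indeed, by \eqref{eq:compare} and its analogue for $u$, it yields \eqref{eq:main} with
\[
C=C(T,X,p)[\bar A]_{B_{p'}}^{1/p'}[\bar B]_{B_p}^{1/p}
\sup_{B_\rho}\|u^{1/p}\|_{A,B_\rho}\|\s^{1/p'}\|_{B,B_\rho}.
\]
\end{remark}

\end{document}
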